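\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}^3}
\newcommand{\I}{{\mathcal I}}
\newcommand{\Cu}{{\mathcal C}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Chern-Simons-Schr\"odinger system]{Global well-posedness and scattering for the Chern-Simons-Schr\"odinger system with small $L^2$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

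\begin{abstract}
We consider the Chern-Simons-Schr\"odinger system on $\R^2$ in the Coulomb gauge,
\[
i\partial_tu+\Delta u=-2iA\cdot\nabla u+(A_0+|A|^2-g|u|^2)u,\quad u(0)=u_0,
\]
and prove global well-posedness and scattering for all data that are small in the scaling-critical space $L^2$. No symmetry, decay or additional regularity is assumed. The regularity is optimal for iteration, since the solution map is not $C^3$ in $H^s$ when $s<0$. Our estimates hold uniformly when the magnetic flux is smeared over discs of radius $\delta$, and the corresponding solutions converge, uniformly for $t\in\R$, as $\delta\to0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Cauchy problem for the Chern-Simons-Schr\"odinger (CSS) system
\begin{equation}\label{eq:CSS}
\left\{\begin{aligned}
&D_tu=i(D_1^2+D_2^2)u+ig|u|^2u,\\
&\partial_tA_1-\partial_1A_0=-\im(\bar uD_2u),\quad \partial_tA_2-\partial_2A_0=\im(\bar uD_1u),\\
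&\partial_1A_2-\partial_2A_1=-\tfrac12|u|^2.
\end{aligned}\right.
\end{equation}
Here $u$ is a complex-valued function of $(t,x)\in\R\times\R^2$, the potentials $A_0$ and $A=(A_1,A_2)$ are real, $D_t=\partial_t+iA_0$, $D_j=\partial_j+iA_j$, and $g\in\R$. The system was introduced by Jackiw and Pi \cite{JP} and describes planar particles that carry magnetic flux (anyons). In the Coulomb gauge $\operatorname{div}A=0$ it is the case $\delta=0$ of
\begin{equation}\label{eq:main}
i\partial_tu+\Delta u=-2iA\cdot\nabla u+(A_0+|A|^2-g|u|^2)u,\quad u(0)=u_0,
\end{equation}
where
\begin{equation}\label{eq:A}
A=-\tfrac12k_\delta*|u|^2,\qquad A_0=\sum_{j=1}^2k_\delta^j*\big(\im(\bar u\partial_ju)+A_j|u|^2\big).
\end{equation}
With $x^\perp=(-x_2,x_1)$, the kernel is
\[
k_\delta(x)=m_\delta(|x|)\frac{x^\perp}{2\pi|x|^2},\qquad m_0=1,\qquad m_\delta(r)=\min(1,r^2/\delta^2)\quad(\delta>0).
\]
For $\delta>0$ the flux of each particle is spread over a disc of radius $\delta$, as in the model of extended anyons studied in \cite{LR}. Smooth solutions conserve the mass $\norm{u(t)}_{L^2}^2$. For $\delta=0$, Eq. \eqref{eq:main} is invariant under the scaling and Galilean transformations
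\begin{equation}\label{eq:sym}
u\mapsto\lambda u(\lambda^2t,\lambda x),\qquad u\mapsto e^{i(\xi\cdot x-t|\xi|^2)}u(t,x-2t\xi),
\end{equation}
and $L^2$ is the critical space for both.

We recall the earlier results on \eqref{eq:CSS}. Berg\'e, de Bouard and Saut \cite{BBS} proved local well-posedness in $H^2$ and found solutions that blow up. Huh \cite{Huh} proved uniqueness in $H^1$, and Lim \cite{Lim} proved local well-posedness for large data in $H^s$, $s\geq1$. Liu, Smith and Tataru \cite{LST} used the heat gauge to obtain local well-posedness for small data in $H^s$, for every $s>0$. Oh and Pusateri \cite{OP} found a cubic null structure in the Coulomb gauge and proved scattering for small data in weighted Sobolev spaces. For equivariant data the derivative in the nonlinearity disappears, and Liu and Smith \cite{LS} developed the $L^2$ theory in that class. Without equivariance, well-posedness in $L^2$ has to our knowledge remained open, even for small data and short times.

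In the first part of the paper we solve this problem for small data, globally in time. The obstacle is the term $A\cdot\nabla u$. Bilinear estimates recover the derivative with nothing to spare, so one meets logarithmic divergences both in the modulation and in the frequency of $A$. Our starting point is the method of Guo and Wang \cite{GW} for the modified finite-depth-fluid equation, which builds on \cite{IK,Guo}. They treat a cubic derivative nonlinearity by a direct contraction, without a gauge transformation, and remove the logarithmic divergence by combining an $X^{s,b}$ structure with a smoothing structure. We follow that plan, but the smoothing effect we need is one for \emph{two} particles.

There are three steps. First, the magnetic cubic terms in \eqref{eq:main} are given by the operator $L/|x-y|^2$ acting on $u(x)u(y)$, where $L$ is the relative angular momentum. This is the usual pair interaction of anyons, and it is a physical-space form of the null structure of \cite{OP}. The operator $|L|^{1/2}/|x-y|$ is smooth in the sense of Kato \cite{Kato}, so the frequency of $A$ need not be decomposed at all.

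Second, we measure the quadratic variation of $u$ in the associated smoothing norm. A subdivision argument in the style of Young \cite{Young} and of rough path theory \cite{Gub} extends the bilinear estimate from free solutions to the resulting space without loss.

Third, the Duhamel operator is bounded on this space provided that a retarded estimate holds for \emph{three} free particles, with the smoothing operators of two different pairs on its two sides. Estimates of this form go back to Iorio and O'Carroll \cite{IO} for short-range potentials. Ours, Proposition \ref{three}, is scale invariant and is the main new ingredient.

Two recent papers contain related ideas. Bejenaru \cite{Bej} augments the space $V^2$ by local smoothing norms. Hadama \cite{Had} bases an $L^2$ theory for one-dimensional nonlocal equations on a bilinear estimate and a time-ordered estimate of second order.

Our main result reads as follows. The space $F(I)$ is defined in Section 2, and the meaning of the nonlinearity on it is given in Section 5.

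\begin{theorem}\label{t11}
Let $g\in\R$. There is $\varepsilon_0=\varepsilon_0(g)>0$ such that the following holds for all $\delta\geq0$ and $\norm{u_0}_{L^2}\leq\varepsilon_0$, with constants independent of $\delta$.

(a) Existence. Eq. \eqref{eq:main} has a solution $u\in C(\R;L^2)$ which lies in $F(I)$ for every compact interval $I$. It conserves mass, and
\[
\sup_I\norm{u}_{F(I)}+\norm{u}_{L^4(\R\times\R^2)}\les\norm{u_0}_{L^2}.
\]

(b) Uniqueness. For every compact interval $I\ni0$, $u$ is the only solution in $F(I)$. This space contains $C^1(I;H^\infty)$.

(c) Lipschitz continuity. The map $u_0\mapsto u\in L^\infty(\R;L^2)$ is Lipschitz and real analytic.

(d) Persistence of regularity. If $u_0\in H^s$, $s\geq0$, then $u\in C(\R;H^s)$. If $v$ is the solution with another such datum $v_0$, then
\begin{equation}\label{eq:Hs}
\norm{u-v}_{L^\infty(\R;H^s)}\les_s\norm{u_0-v_0}_{H^s}+(\norm{u_0}_{H^s}+\norm{v_0}_{H^s})\norm{u_0-v_0}_{L^2}.
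\end{equation}
Data in $H^\infty$ give classical solutions, which satisfy \eqref{eq:CSS} when $\delta=0$.

(e) Scattering. If $u_0\in H^s$, $s\geq0$, then the limits $u_\pm=\lim_{t\to\pm\infty}e^{-it\Delta}u(t)$ exist in $H^s$. The maps $u_0\mapsto u_\pm$ are bi-Lipschitz bijections of the ball $\{\norm{\phi}_{L^2}\leq\varepsilon_0/2\}$.
\end{theorem}

\begin{remark}
By (b)--(d), the solution map is the unique continuous extension of the classical one. For large positive $g$ some restriction on the mass is necessary for global existence \cite{BBS}. We do not treat the local theory for large $L^2$ data.
\end{remark}

The regularity in Theorem \ref{t11} cannot be lowered by iteration.

\begin{theorem}\label{illposed}
Let $\delta=0$, $s<0$ and $T>0$. The solution map does not extend to a $C^3$ map from a neighborhood of $0$ in $H^s$ to $C([-T,T];H^s)$.
\end{theorem}

In the second part we let the radius of the flux shrink to zero. Write $S^\delta(u_0)$ for the solution given by Theorem \ref{t11}.

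\begin{theorem}\label{limit}
Let $s\geq0$, $u_0\in H^s$ and $\norm{u_0}_{L^2}\leq\varepsilon_0$. Then
\[
\lim_{\delta\to0}\norm{S^\delta(u_0)-S^0(u_0)}_{L^\infty(\R;H^s)}=0.
\]
\end{theorem}

As in \cite{GW}, the proof regards the difference of the two equations as a forcing term and relies on the uniformity in $\delta$.

Section 2 introduces the function spaces, and Section 3 proves the bilinear estimate in them. Section 4 contains the three-body estimate, which is applied to the nonlinearity in Section 5. The three theorems are proved in Sections 6, 7 and 8.

\section{Notation and Definitions}

Implicit constants may depend on $g$, but never on $\delta$, on a time interval, or on the truncation parameter $n$ below. We write $\norm{\cdot}_2$ and $\jb{\cdot,\cdot}$ for the norm and the inner product of $L^2$ in the space variables. In every dimension we put
\[
U(t)=e^{it\Delta},\qquad \I_af(t)=\int_a^tU(t-t')f(t')\,dt',\qquad u^a(t)=U(t-a)u(a).
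\]
Thus $u^a$ is the free solution which agrees with $u$ at time $a$. A pair $(q,r)$ is admissible if $1/q+1/r=1/2$ and $2<q\leq\infty$. The letters $I,J$ denote compact intervals.

For functions on $\R^2$ let $(u\otimes v)(x,y)=u(x)v(y)$. On $\R^2\times\R^2$ we use the orthonormal coordinates $p=(x-y)/\sqrt2$ and $(x+y)/\sqrt2$. The operator $L=-ip^\perp\cdot\nabla_p$ has spectrum $\Z$ and commutes with $|p|$. Define the self-adjoint operators
\[
\Lambda=|p|^{-1}|L|^{1/2},\qquad \Pi^n=1_{|p|\geq1/n}1_{|L|\leq n},\qquad\Lambda^n=\Pi^n\Lambda\quad(n\geq1).
\]
Here $n$ is an index and not a power. The operator $\Lambda^n$ is bounded, and $\norm{\Lambda^n\Psi}_2$ increases to $\norm{\Lambda\Psi}_2\in[0,\infty]$ for every $\Psi\in L^2(\R^4)$. For $u,v\in C(I;L^2)$ let
\[
B_I(u,v)=\norm{\Lambda(u\otimes v)}_{L^2(I\times\R^4)}.
\]
Exchanging $x$ and $y$ rotates $p$ by $\pi$, so $B_I$ is symmetric. Our smoothing norm is
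\[
\norm{u}_{S(I)}=\sup_{t\in I}\norm{u(t)}_2+\sup_{\norm{\phi}_2\leq1}B_I(u,U\phi).
\]
We combine it with quadratic variation by setting
\begin{align*}
\omega_u(I)&=\sup\sum_j\norm{u-u^{t_j}}_{S([t_j,t_{j+1}])}^2,\\
\norm{u}_{Z(I)}&=\sup_{t\in I}\norm{u(t)}_2+\omega_u(I)^{1/2},
\end{align*}
where the first supremum runs over all finite partitions $(t_j)$ of $I$. Let $Z(I)$ consist of the $u\in C(I;L^2)$ of finite norm. This norm dominates that of $C(I;L^2)$ and is lower semicontinuous on $C(I;L^2)$. Hence $Z(I)$ is a Banach space.

Lemma \ref{duhamel} below shows that $C^1(I;H^\infty)\subset Z(I)$. We define $F(I)$ as the closure of $C^1(I;H^\infty)$ in $Z(I)$, with the same norm. Forcing terms $f\in L^1(I;L^2)$ are measured by
\[
\norm{f}_{N(I)}=\sup\Big\{\int_I|\jb{f(t),w(t)}|\,dt:\ \norm{w}_{Z(I)}\leq1\Big\}.
\]

For integers $\nu\geq1$ let $H_\nu=-\partial_\rho^2-\rho^{-1}\partial_\rho+\nu^2\rho^{-2}$ on $L^2(\R_+,\rho\,d\rho)$. It is diagonalized by the Hankel transform of order $\nu$. We use standard properties of the Bessel functions \cite{Wat}, in particular the Weber-Schafheitlin formulas
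\begin{equation}\label{eq:WS}
\int_0^\infty J_\nu^2\,\frac{d\rho}\rho=\frac1{2\nu},\qquad
\int_0^\infty J_\mu J_\nu\,\frac{d\rho}\rho=\frac2\pi\,\frac{\sin(\pi(\mu-\nu)/2)}{\mu^2-\nu^2},
\end{equation}
valid for distinct $\mu,\nu>0$.

\section{Properties of the spaces $Z(I)$}

We begin with free solutions. The following identity is known (see \cite{Simon,BPST}). We include the proof because the exact constant will be used.

\begin{lemma}\label{free}
For $\nu\geq1$,
\begin{equation}\label{eq:kato}
\int_\R\norm{\rho^{-1}e^{-itH_\nu}h}_{L^2(\rho d\rho)}^2\,dt=\frac\pi{2\nu}\norm{h}_{L^2(\rho d\rho)}^2.
\end{equation}
Consequently, for $\Psi\in L^2(\R^4)$,
\begin{equation}\label{eq:free}
\int_\R\norm{\Lambda U(t)\Psi}_2^2\,dt\leq\frac\pi2\norm{\Psi}_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $h(\rho)=\int_0^\infty J_\nu(\kappa\rho)\tilde h(\kappa)\kappa\,d\kappa$. By Plancherel's theorem in the variable $\kappa^2$,
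\[
\int_\R|e^{-itH_\nu}h(\rho)|^2dt=\pi\int_0^\infty J_\nu(\kappa\rho)^2|\tilde h(\kappa)|^2\kappa\,d\kappa.
\]
Integration against $d\rho/\rho$ and \eqref{eq:WS} give \eqref{eq:kato}. On the eigenspace $L=\ell\neq0$ the operator $-\Delta_p$ acts as $H_{|\ell|}$ in the variable $|p|$, while $\Lambda$ vanishes on the eigenspace $L=0$. The evolution in the other two variables is unitary and commutes with $\Lambda$. Summing over $\ell$ proves \eqref{eq:free}.
\end{proof}

\begin{lemma}\label{basic}
(a) We have $\omega_u([a,c])+\omega_u([c,b])\leq\omega_u([a,b])$. In particular $\norm{u}_{Z(J)}\leq\norm{u}_{Z(I)}$ for $J\subset I$.

(b) We have $\norm{U\phi}_{Z(I)}=\norm{\phi}_2$ and $\norm{u}_{S(I)}\les\norm{u}_{Z(I)}$.

(c) For every partition of $I$,
\begin{equation}\label{eq:V2}
\sum_j\norm{U(-t_{j+1})u(t_{j+1})-U(-t_j)u(t_j)}_2^2\leq\omega_u(I).
\end{equation}
If $(q,r)$ is admissible, then $\norm{u}_{L^q(I;L^r)}\les_q\norm{u}_{Z(I)}$.
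\end{lemma}
\begin{proof}
Part (a), the identity in (b), and \eqref{eq:V2} follow from the definitions. For the inequality in (b), let $a=\min I$, write $u=(u-u^a)+u^a$, and apply \eqref{eq:free} to $u^a\otimes U\phi$. By \eqref{eq:V2}, the $V^2$ norm of $U(-t)u(t)$ is $O(\norm{u}_{Z(I)})$. The last assertion then follows from the embedding $V^2\subset U^q$, $2<q<\infty$, for right-continuous functions \cite{KT,HHK}, and from the Strichartz estimate $\norm{U\phi}_{L^qL^r}\les\norm{\phi}_2$ applied to $U^q$ atoms.
\end{proof}

The norm of $Z(I)$ controls $B_I(u,v)$ by definition when one factor is a free solution. We now show that neither factor has to be free.

\begin{proposition}\label{bilinear}
For $u,v\in Z(I)$ we have $B_I(u,v)\les\norm{u}_{Z(I)}\norm{v}_{Z(I)}$.
\end{proposition}
\begin{proof}
Assume that both norms equal $1$, and fix $n$. For $[a,b]\subset I$ put
\begin{align*}
\omega(a,b)&=\omega_u([a,b])+\omega_v([a,b]),\\
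\Phi(a,b)&=\norm{\Lambda^n[(u-u^a)\otimes(v-v^a)]}_{L^2([a,b]\times\R^4)}.
\end{align*}
Let $a\leq c\leq b$. On $[c,b]$ we use the identity
\begin{align*}
(u-u^a)\otimes(v-v^a)={}&(u-u^c)\otimes(v-v^c)+(u^c-u^a)\otimes(v-v^a)\\
&+(u-u^c)\otimes(v^c-v^a).
\end{align*}
The functions $u^c-u^a$ and $v^c-v^a$ are free solutions whose $L^2$ norms are at most $\omega(a,b)^{1/2}$. The $S([c,b])$ norms of $v-v^a$ and $u-u^c$ obey the same bound. Therefore
\begin{equation}\label{eq:split}
\Phi(a,b)\leq\big(\Phi(a,c)^2+\Phi(c,b)^2\big)^{1/2}+2\omega(a,b).
\end{equation}

Fix a partition $(t_j)$ of $I$. For partition points $a\leq b$ let
\[
E(a,b)^2=\sum_{a\leq t_j<b}\Phi(t_j,t_{j+1})^2.
\]
We claim that
\begin{equation}\label{eq:sew}
\Phi(a,b)\leq E(a,b)+14\,\omega(a,b),
\end{equation}
and argue by induction on the number of cells in $[a,b]$. The case $a=b$ is trivial. If $a<b$, let $c$ be the last partition point in $[a,b)$ with $\omega(a,c)\leq\omega(a,b)/2$, and let $c'$ be the next partition point. Either $c'=b$ or $\omega(a,c')>\omega(a,b)/2$. In both cases $\omega(c',b)\leq\omega(a,b)/2$, by Lemma \ref{basic}(a). We apply \eqref{eq:split} twice, then the induction hypothesis on $[a,c]$ and $[c',b]$ together with the triangle inequality in $\R^3$:
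\begin{align*}
\Phi(a,b)&\leq\big(\Phi(a,c)^2+\Phi(c,c')^2+\Phi(c',b)^2\big)^{1/2}+4\omega(a,b)\\
&\leq E(a,b)+\Big(\frac{14}{\sqrt2}+4\Big)\omega(a,b).
\end{align*}
Since $14/\sqrt2+4<14$, this proves \eqref{eq:sew}.

Now take $[a,b]=I$. The operator $\Lambda^n$ is bounded, and $U(-t)u(t)$ and $U(-t)v(t)$ are uniformly continuous. Hence $E(a,b)\to0$ as the mesh tends to zero, and $\Phi(a,b)\leq28$. Letting $n\to\infty$ gives $B_I(u-u^a,v-v^a)\leq28$. The remaining part of $u\otimes v$ is $u^a\otimes v+(u-u^a)\otimes v^a$, which is controlled by Lemma \ref{basic}(b).
\end{proof}

\section{A Three-Body Estimate}

In this section $x_1,x_2,x_3$ denote points of $\R^2$. On functions of $(x_1,x_2,x_3)$, we write $\Lambda_{jk}$ for $\Lambda$ acting in $(x_j,x_k)$, and similarly for $L$, $\Pi^n$ and $\Lambda^n$.

\begin{proposition}\label{three}
For $J=[a,b]$ and all $n,n'\geq1$,
\[
\norm{\Lambda_{12}^{n'}\I_a\Lambda_{13}^nG}_{L^2(J\times\R^6)}\les\norm{G}_{L^2(J\times\R^6)}.
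\]
\end{proposition}

Without the time ordering this would follow from \eqref{eq:free}. Since both time exponents equal $2$, the Christ-Kiselev lemma does not apply. We first prove a square function estimate in which all the Bessel operators act on the \emph{same} function. Let $\mathcal H=L^2(\R\times\R_+,dt\,\rho\,d\rho)$ and
\[
\mathcal K_\nu f(t)=\rho^{-1}\int_{-\infty}^te^{-i(t-t')H_\nu}\big(\rho^{-1}f(t')\big)\,dt'.
\]

\begin{lemma}\label{square}
For $f\in C_c^\infty(\R\times\R_+)$,
\begin{equation}\label{eq:square}
\sum_{\nu\geq1}\nu^2\norm{\mathcal K_\nu f}_{\mathcal H}^2\les\norm{f}_{\mathcal H}^2.
\end{equation}
Hence $\mathcal K_\nu$ extends to $\mathcal H$, and \eqref{eq:square} also holds for functions with values in a Hilbert space.
\end{lemma}
\begin{proof}
For $\im\kappa>0$, the kernel of $(H_\nu-\kappa^2)^{-1}$ with respect to $\rho'd\rho'$ is
\[
\mathcal G_{\nu,\kappa}(\rho,\rho')=\frac{i\pi}2J_\nu(\kappa\rho_<)H^{(1)}_\nu(\kappa\rho_>),
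\]
where $\rho_<=\min(\rho,\rho')$, $\rho_>=\max(\rho,\rho')$ and $H^{(1)}_\nu=J_\nu+iY_\nu$. For fixed $\nu\geq1$ and for $\rho,\rho'$ in a compact subset of $\R_+$, this kernel is bounded and continuous on $\{\im\kappa\geq0,\ \kappa\neq0\}$.

Let $\tilde f(E)=\int e^{itE}f(t)\,dt$. We take the Fourier transform of $e^{-\epsilon t}\mathcal K_\nu f$ and let $\epsilon\downarrow0$, using dominated convergence for $\rho$ in compact sets. This gives
\[
\rho\,\widetilde{\mathcal K_\nu f}(E,\rho)=-i\int_0^\infty\mathcal G_{\nu,\kappa}(\rho,\rho')\,\rho'\tilde f(E,\rho')\,\frac{d\rho'}{\rho'},\qquad\kappa=\sqrt{E+i0}.
\]
Regard $\mathcal G_{\nu,\kappa}$ as an integral operator on $L^2(d\rho/\rho)$. By Plancherel's theorem and dilation invariance, it suffices to prove
\begin{equation}\label{eq:stat}
\sum_{\nu\geq1}\nu^2\norm{\mathcal G_{\nu,\kappa}h}^2\les\norm{h}^2\qquad\text{for }\kappa=i\text{ and }\kappa=1.
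\end{equation}
Here and in the rest of the proof, norms and inner products are those of $L^2(d\rho/\rho)=L^2(\R,d\sigma)$, where $\rho=e^\sigma$.

For $\kappa=i$ we have $\mathcal G_{\nu,i}=(-\partial_\sigma^2+e^{2\sigma}+\nu^2)^{-1}$. Its norm is at most $\nu^{-2}$, and \eqref{eq:stat} follows.

For $\kappa=1$ we compare $\mathcal G_{\nu,1}$ with the resolvent of a self-adjoint realization $T$ of $-\partial_\sigma^2-e^{2\sigma}$. This operator is a classical example \cite{Tit}, and we use Weyl's theory as presented in \cite{Wei}. The equation $-f''-e^{2\sigma}f=-\mu^2f$ is Bessel's equation of order $\mu$ in $\rho$. As $\rho\to\infty$,
\begin{equation}\label{eq:asym}
J_\mu(\rho)+iY_\mu(\rho)=\sqrt{\frac2{\pi\rho}}\,e^{i(\rho-\mu\pi/2-\pi/4)}\big(1+O(\rho^{-1})\big),
\end{equation}
and this expansion may be differentiated. So $+\infty$ is a limit circle endpoint, while $-\infty$ is a limit point endpoint. We define $T$ by the boundary condition that the Wronskian in $\sigma$ of $f$ and $J_{1/2}(e^\sigma)$ tends to zero at $+\infty$.

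Split the line at $\sigma=0$. On the right half-line the resolvent is compact, and on the left the potential tends to zero. Hence the essential spectrum of $T$ is $[0,\infty)$. An eigenfunction with eigenvalue $-\mu^2$, $\mu>0$, is a multiple of $J_\mu(e^\sigma)$. By \eqref{eq:asym} it satisfies the boundary condition only if $\sin(\pi(\mu-\frac12)/2)=0$. Therefore
\[
\operatorname{spec}T\subset[0,\infty)\cup\{-(2j+\tfrac12)^2:\ j=0,1,2,\dots\}.
\]
The quantity $\nu^2(w+\nu^2)^{-2}$ is at most $\nu^{-2}$ for $w\geq0$, and at most $(\nu-\mu)^{-2}$ for $w=-\mu^2$. Its sum over the integers $\nu\geq1$ is thus bounded on $\operatorname{spec}T$. The spectral theorem yields
\begin{equation}\label{eq:sa}
\sum_{\nu\geq1}\nu^2\norm{(T+\nu^2)^{-1}h}^2\les\norm{h}^2.
\end{equation}

Put $\alpha_\nu=\pi(\nu-\frac12)/2$, so that $\cot\alpha_\nu=\pm1$. By \eqref{eq:asym}, the solution of order $\nu$ that satisfies the boundary condition is $\cos\alpha_\nu\,J_\nu-\sin\alpha_\nu\,Y_\nu$. Hence $(T+\nu^2)^{-1}$ has the kernel $\frac\pi2J_\nu(\rho_<)(\cot\alpha_\nu\,J_\nu-Y_\nu)(\rho_>)$, and
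\[
\mathcal G_{\nu,1}h=(T+\nu^2)^{-1}h+\frac\pi2(i-\cot\alpha_\nu)\jb{h,J_\nu}J_\nu.
\]
By \eqref{eq:WS}, the functions $\sqrt{2\nu}J_\nu$ with $\nu$ of a fixed parity are orthonormal. Thus
\[
\sum_{\nu\geq1}\nu^2|\jb{h,J_\nu}|^2\norm{J_\nu}^2=\frac14\sum_{\nu\geq1}|\jb{h,\sqrt{2\nu}J_\nu}|^2\leq\frac12\norm{h}^2.
\]
Together with \eqref{eq:sa} this proves \eqref{eq:stat}. The Hilbert-valued version follows by expanding in an orthonormal basis.
\end{proof}

We pass to the orthonormal Jacobi coordinates
\[
X=\frac{x_1+x_2+x_3}{\sqrt3},\qquad p=\frac{x_1-x_2}{\sqrt2},\qquad z=\frac{x_1+x_2-2x_3}{\sqrt6}.
\]
Let $(p',z')$ be obtained by exchanging $x_2$ and $x_3$. The map $(p,z)\mapsto(p',z')$ is orthogonal, and $p'=\frac12p+\frac{\sqrt3}2z$. The operator $\Lambda_{12}$ acts in $p$ with $(z,X)$ fixed, and $\Lambda_{13}$ acts in $p'$ with $(z',X)$ fixed. Both commute with $e^{it\Delta_X}$. After conjugation by this group, $X$ is only a parameter. So it suffices to prove Proposition \ref{three} on $\R^4=\{(p,z)\}$.

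Use polar coordinates $(\rho,\theta)\in\R_+\times\Sp$ there, and let $\Omega=(1-\Delta_{\Sp})^{1/2}$. Its eigenvalues are $\nu=1,2,\dots$, and we denote the eigenprojections by $E_\nu$. If $\Omega Y=\nu Y$, then
\begin{equation}\label{eq:radial}
U(t)\big(\rho^{-1}h(\rho)Y(\theta)\big)=\rho^{-1}(e^{-itH_\nu}h)(\rho)\,Y(\theta).
\end{equation}
By homogeneity $\Lambda_{1k}=\rho^{-1}\Theta_k$ for $k=2,3$, where $\Theta_k$ is self-adjoint on $L^2(\Sp)$. The operators $\Theta_2$ and $\Theta_3$ are singular on the circles
\[
\Gamma_2=\Sp\cap\{p=0\},\qquad\Gamma_3=\Sp\cap\{p'=0\},
\]
respectively. These circles are disjoint.

\begin{lemma}\label{sphere}
Let $k\in\{2,3\}$. In the norm of $L^2(\Sp)$:

(a) $\norm{\Theta_kE_\nu f}\leq\nu^{1/2}\norm{f}$;

(b) if $\zeta\in C^\infty(\Sp)$ vanishes near $\Gamma_k$, then $\norm{\Theta_k(\zeta f)}\les_\zeta\norm{\Omega^{1/2}f}$.
\end{lemma}
\begin{proof}
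By orthogonal invariance we may take $k=2$. Let $Y=E_\nu f$ and $\Psi=\rho^{-1}hY$, where $\norm{h}_{L^2(\rho d\rho)}=1$. By \eqref{eq:radial}, \eqref{eq:kato} and \eqref{eq:free},
\[
\frac\pi{2\nu}\norm{\Theta_2Y}^2=\int_\R\norm{\Lambda_{12}U(t)\Psi}_2^2\,dt\leq\frac\pi2\norm{Y}^2,
\]
which is (a). In (b), $\zeta f$ is supported in a set $\{|p|\geq c\}$, and this set is invariant under rotations of $p$. Moreover $L_{12}$ commutes with $\Omega$, and $|L_{12}|\leq\Omega$. Hence $\norm{\Theta_2(\zeta f)}\leq c^{-1}\norm{\Omega^{1/2}(\zeta f)}$. Finally, multiplication by $\zeta$ is bounded on $H^{1/2}(\Sp)$.
\end{proof}

Let $\mathcal A_k$ be the set of finite sums of eigenfunctions of $L_{1k}$ that belong to $C_c^\infty(\R\times\R^4)$ and are supported away from the plane spanned by $\Gamma_k$. Note that $\Lambda_{1k}\mathcal A_k\subset\mathcal A_k$. Define
\[
\norm{u}_M=\norm{\rho^{-1}\Omega^{1/2}u}_{L^2(\R\times\R^4)}.
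\]

\begin{lemma}\label{morawetz}
Let $G\in\mathcal A_k$, and let $u(t)$ be the integral of $U(t-t')\Lambda_{1k}G(t')$ over $t'<t$ or over $t'>t$. Then $\norm{u}_M\les\norm{G}_{L^2}$.
\end{lemma}
\begin{proof}
Time reversal combined with complex conjugation exchanges the two cases, so we consider the first. Write $G=\rho^{-1}f$ and regard $f$ as an $L^2(\Sp)$-valued element of $\mathcal H$, of norm $\norm{G}_{L^2}$. The bounded operator $(\Theta_kE_\nu)^*$ extends $E_\nu\Theta_k$. It acts only in $\theta$, so it commutes with $\mathcal K_\nu$. Using \eqref{eq:radial}, Lemma \ref{sphere}(a) and Lemma \ref{square}, we obtain
\[
\norm{u}_M^2=\sum_{\nu\geq1}\nu\norm{(\Theta_kE_\nu)^*\mathcal K_\nu f}_{\mathcal H}^2\leq\sum_{\nu\geq1}\nu^2\norm{\mathcal K_\nu f}_{\mathcal H}^2\les\norm{G}_{L^2}^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
Let $G\in\mathcal A_3$ and $G'\in\mathcal A_2$, and set
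\[
u(t)=\int_{-\infty}^tU(t-t')\Lambda_{13}G(t')\,dt',\qquad v(t)=\int_t^\infty U(t-t')\Lambda_{12}G'(t')\,dt'.
\]
We will show that
\begin{equation}\label{eq:form}
\Big|\int_\R\jb{u,\Lambda_{12}G'}\,dt\Big|\les\norm{G}_{L^2}\norm{G'}_{L^2}.
\end{equation}
This suffices by duality. Indeed, $\Lambda_{1k}$ is bounded on $\Pi_{1k}^nL^2(J\times\R^4)$, and the elements of $\mathcal A_k$ that lie in this space are dense in it.

Choose a real $\chi\in C^\infty(\Sp)$ equal to $1$ near $\Gamma_2$ and to $0$ near $\Gamma_3$, and extend it to $\R^4$ with homogeneity zero. Then
\[
[\Delta,\chi]=\rho^{-2}[\Delta_{\Sp},\chi].
\]
The functions $u,v$ are smooth, and Schwartz in space. The derivatives of $\chi$ of order at most two are locally integrable in $\R^4$, so integration by parts leaves no contribution at the origin. Therefore
\[
\frac d{dt}\jb{\chi u,v}=-i\jb{[\Delta,\chi]u,v}+\jb{\Lambda_{13}G,\chi v}-\jb{\chi u,\Lambda_{12}G'}.
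\]
Now $u$ vanishes for large negative times and $v$ for large positive times. Integrating, we find
\begin{align*}
\int\jb{u,\Lambda_{12}G'}\,dt={}&\int\jb{\Lambda_{12}(1-\chi)u,G'}\,dt+\int\jb{G,\Lambda_{13}\chi v}\,dt\\
&-i\int\jb{[\Delta,\chi]u,v}\,dt.
\end{align*}
By Lemma \ref{sphere}(b), the first two terms are $O(\norm{u}_M\norm{G'}_{L^2})$ and $O(\norm{G}_{L^2}\norm{v}_M)$. The commutator $[\Delta_{\Sp},\chi]$ is a differential operator of order one, so it maps $H^{1/2}(\Sp)$ to $H^{-1/2}(\Sp)$. Hence the third term is $O(\norm{u}_M\norm{v}_M)$. Lemma \ref{morawetz} now gives \eqref{eq:form}.
\end{proof}

We will use the proposition in the following one-particle form.

\begin{corollary}\label{cor}
Let $J=[a,b]$, $\norm{\phi}_2\leq1$ and $G\in L^2(J\times\R^4)$, and define
\[
\T G(t,x)=\int_{\R^2}(\Lambda^nG)(t,x,y)\,\overline{U(t)\phi(y)}\,dy.
\]
Then $\T G\in L^2(J;L^2)$ and $\norm{\I_a\T G}_{S(J)}\les\norm{G}_{L^2(J\times\R^4)}$.
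\end{corollary}
\begin{proof}
The first claim holds because $\Lambda^n$ is bounded. Let $\norm{\psi}_2\leq1$. Then
\[
\jb{\I_a\T G(t),U(t)\psi}=\int_a^t\jb{G,\Lambda^n(U\psi\otimes U\phi)}\,dt',
\]
so \eqref{eq:free} bounds the $L^\infty L^2$ norm. Next let $\mathbf G(t)=G(t,x_1,x_3)\,(U(t)\psi)(x_2)$. The free group on $\R^6$ is the tensor product of three unitary groups, and hence
\[
(\I_a\T G\otimes U\psi)(t,x_1,x_2)=\int_{\R^2}(\I_a\Lambda_{13}^n\mathbf G)(t,x_1,x_2,x_3)\,\overline{U(t)\phi(x_3)}\,dx_3.
\]
Apply $\Lambda_{12}^{n'}$, the Cauchy-Schwarz inequality in $x_3$, and Proposition \ref{three}. Letting $n'\to\infty$, we get $B_J(\I_a\T G,U\psi)\les\norm{G}_{L^2}$.
\end{proof}

\section{Multilinear Estimates}

We first bound the Duhamel operator.

\begin{lemma}\label{duhamel}
Let $t_*\in I$ and $f\in L^1(I;L^2)$. Then
\begin{equation}\label{eq:duh}
\norm{\I_{t_*}f}_{Z(I)}^2\les\sup\sum_j\norm{f}_{N([t_j,t_{j+1}])}^2,
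\end{equation}
the supremum being over partitions of $I$. In particular, for admissible $(q,r)$,
\begin{equation}\label{eq:dual}
\norm{\I_{t_*}f}_{Z(I)}\les_q\norm{f}_{L^{q'}(I;L^{r'})}.
\end{equation}
\end{lemma}
\begin{proof}
We claim that for every $J=[a,b]\subset I$,
\begin{equation}\label{eq:SN}
\norm{\I_af}_{S(J)}\les\norm{f}_{N(J)}.
\end{equation}
The $L^\infty L^2$ bound follows by testing against free solutions. For the other part, let $\phi$, $G$ and $\T$ be as in Corollary \ref{cor}. By Fubini's theorem,
\[
\int_J\jb{\Lambda^n(\I_af\otimes U\phi),G}\,dt=\int_J\jb{f,w}\,dt,\qquad w(t)=\int_t^bU(t-t')\T G(t')\,dt'.
\]
Here $\norm{w(t)}_2=\norm{\I_t\T G(b)}_2$. On any $[c,c']\subset J$ we have $w-w^c=-\I_c\T G$. So Corollary \ref{cor} gives
\[
\norm{w(t)}_2\les\norm{G}_{L^2},\qquad\norm{w-w^c}_{S([c,c'])}\les\norm{G}_{L^2([c,c']\times\R^4)}.
\]
Summing squares over a partition, we obtain $\norm{w}_{Z(J)}\les\norm{G}_{L^2}$. This proves \eqref{eq:SN}.

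For $u=\I_{t_*}f$ we have $u-u^{t_j}=\I_{t_j}f$. Hence \eqref{eq:SN} bounds $\omega_u(I)$ by the right side of \eqref{eq:duh}. Also $\sup_t\norm{u(t)}_2\leq\norm{f}_{N(I)}$, and \eqref{eq:duh} follows. Finally, $\norm{f}_{N(J)}\les\norm{f}_{L^{q'}(J;L^{r'})}$ by Lemma \ref{basic}(c). Since $q'\leq2$, this gives \eqref{eq:dual}.
\end{proof}

We now expand the nonlinearity. We have $\im(\bar u\nabla u)=-i\bar u\nabla u+\frac i2\nabla|u|^2$ and $\operatorname{div}k_\delta=0$. So the right side of \eqref{eq:main} equals
\[
\mathcal N_\delta(u)=\Cu_\delta(u,u,u)-g|u|^2u+\Q_\delta^1(u,\dots,u)+\Q_\delta^2(u,\dots,u),
\]
where
\begin{align*}
\Cu_\delta(u_1,u_2,u_3)(x)&=i\int k_\delta(x-y)\cdot(\nabla_x-\nabla_y)[u_1(x)u_2(y)]\,\overline{u_3(y)}\,dy,\\
\Q_\delta^1(u_1,\dots,u_5)&=\tfrac14\big(k_\delta*(u_1\bar u_2)\big)\cdot\big(k_\delta*(u_3\bar u_4)\big)\,u_5,\\
\Q_\delta^2(u_1,\dots,u_5)&=-\tfrac12u_5\sum_{j=1}^2k_\delta^j*\big[\big(k_\delta^j*(u_1\bar u_2)\big)u_3\bar u_4\big].
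\end{align*}
These real-multilinear maps are continuous on $H^\infty$, because $\norm{k_\delta*f}_{L^\infty}\les\norm{f}_{L^1}+\norm{f}_{L^\infty}$. The next lemma expresses the null structure. In it $m_\delta$ stands for $m_\delta(|x-y|)$.

\begin{lemma}\label{null}
For $u_1,u_2,u_3\in H^\infty$ and $w\in L^2$,
\begin{equation}\label{eq:null}
|\jb{\Cu_\delta(u_1,u_2,u_3),w}|\leq\frac1{2\pi}\norm{m_\delta\Lambda(u_1\otimes u_2)}_2\norm{\Lambda(w\otimes u_3)}_2.
\end{equation}
The same bound holds for $\Cu_\delta-\Cu_0$, with $m_\delta-1$ in place of $m_\delta$.
\end{lemma}
\begin{proof}
Since $x-y=\sqrt2p$ and $\nabla_x-\nabla_y=\sqrt2\nabla_p$, we have
\[
ik_\delta(x-y)\cdot(\nabla_x-\nabla_y)=-\frac{m_\delta}{2\pi}\frac L{|p|^2}.
\]
Therefore
\[
\jb{\Cu_\delta(u_1,u_2,u_3),w}=-\frac1{2\pi}\int_{\R^4}\frac{m_\delta}{|p|^2}\,L(u_1\otimes u_2)\,\overline{w\otimes u_3}\,dx\,dy.
\]
The integral converges absolutely, as $|k_\delta(x)|\les|x|^{-1}$. On each circle on which $|p|$ and $x+y$ are constant, expand both functions in Fourier series and write $\ell=\operatorname{sgn}(\ell)|\ell|^{1/2}|\ell|^{1/2}$ for the eigenvalue of $L$. The Cauchy-Schwarz inequality gives both claims.
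\end{proof}

For $u_j\in C^1(I;H^\infty)$ and $t_*\in I$ set
\begin{align*}
\D_\delta^3(u_1,u_2,u_3)&=-i\I_{t_*}\big[\Cu_\delta(u_1,u_2,u_3)-gu_1u_2\bar u_3\big],\\
\D_\delta^5(u_1,\dots,u_5)&=-i\I_{t_*}(\Q_\delta^1+\Q_\delta^2)(u_1,\dots,u_5).
\end{align*}
These functions again belong to $C^1(I;H^\infty)$.

\begin{proposition}\label{multi}
For $d=3,5$,
\[
\norm{\D_\delta^d(u_1,\dots,u_d)}_{Z(I)}\les\prod_{j=1}^d\norm{u_j}_{Z(I)}.
\]
Hence $\D_\delta^d$ has a unique continuous extension $F(I)^d\to F(I)$.
\end{proposition}
\begin{proof}
Let $J\subset I$. Lemma \ref{null} and Proposition \ref{bilinear} give
\[
\norm{\Cu_\delta(u_1,u_2,u_3)}_{N(J)}\les B_J(u_1,u_2)\norm{u_3}_{Z(I)}.
\]
The quantity $B_J(u_1,u_2)^2$ is additive in $J$. So \eqref{eq:duh} and Proposition \ref{bilinear} imply
\begin{equation}\label{eq:tri}
\norm{\I_{t_*}\Cu_\delta(u_1,u_2,u_3)}_{Z(I)}\les B_I(u_1,u_2)\norm{u_3}_{Z(I)}\les\prod_{j=1}^3\norm{u_j}_{Z(I)}.
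\end{equation}

The other terms need only the Strichartz norms. The Hardy-Littlewood-Sobolev inequality gives $\norm{\,|k_0|*|f|\,}_{L^4}\les\norm{f}_{L^{4/3}}$, and $|k_\delta|\leq|k_0|$. With $W=L_t^8L_x^{8/3}$, H\"older's inequality yields
\begin{equation}\label{eq:quintic}
\begin{aligned}
\norm{u_1u_2\bar u_3}_{L_{t,x}^{4/3}}&\leq\norm{u_1}_{L_{t,x}^4}\norm{u_2}_{L_{t,x}^4}\norm{u_3}_{L_{t,x}^4},\\
\norm{\Q_\delta^1}_{L_{t,x}^{4/3}}&\les\norm{u_1}_W\norm{u_2}_W\norm{u_3}_W\norm{u_4}_W\norm{u_5}_{L_{t,x}^4},\\
\norm{\Q_\delta^2}_{L_t^{8/7}L_x^{8/5}}&\les\norm{u_1}_W\norm{u_2}_W\norm{u_3}_{L_{t,x}^4}\norm{u_4}_{L_{t,x}^4}\norm{u_5}_W.
\end{aligned}
\end{equation}
The pairs $(4,4)$ and $(8,8/3)$ are admissible, so \eqref{eq:dual} and Lemma \ref{basic}(c) finish the proof.
\end{proof}

Write $\D_\delta(u)=\D_\delta^3(u,u,u)+\D_\delta^5(u,\dots,u)$, with $t_*=0\in I$. We call $u\in F(I)$ a \emph{solution} of \eqref{eq:main} if
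\begin{equation}\label{eq:int}
u=Uu_0+\D_\delta(u).
\end{equation}
In that case $\mathcal N_\delta(u_n)\to i\partial_tu+\Delta u$ in distributions, for every sequence $u_n\in C^1(I;H^\infty)$ that converges to $u$ in $F(I)$. By the same approximation, a solution also satisfies the integral equation on any subinterval, with any point of it as initial time.

\section{Proof of Theorem \ref{t11}}

Let $I\ni0$. By Proposition \ref{multi} we can choose $\varepsilon_0$, independently of $I$ and $\delta$, so that
\begin{equation}\label{eq:contr}
\norm{\D_\delta(u)-\D_\delta(v)}_{F(I)}\leq\tfrac14\norm{u-v}_{F(I)}\quad\text{if }\norm{u}_{F(I)},\norm{v}_{F(I)}\leq2\varepsilon_0.
\end{equation}
The free solution $Uu_0$ lies in $F(I)$ and has norm $\norm{u_0}_2$. So \eqref{eq:int} has exactly one solution in the ball of radius $2\varepsilon_0$. Two such solutions satisfy
\begin{equation}\label{eq:lip}
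\norm{u-v}_{F(I)}\leq\tfrac43\norm{u_0-v_0}_2,\qquad\norm{\D_\delta(u)-\D_\delta(v)}_{F(I)}\leq\tfrac13\norm{u_0-v_0}_2.
\end{equation}
Restriction does not increase the norm, so these solutions fit together to a global one. With Lemma \ref{basic}(c), this proves the bound in (a) and the Lipschitz continuity in (c).

To obtain analyticity, define real-multilinear maps $M_n$ on $L^2$ by $M_1(\phi)=U\phi$ and
\[
M_n=\sum_{d=3,5}\ \sum_{n_1+\dots+n_d=n}\D_\delta^d(M_{n_1},\dots,M_{n_d}),\qquad n\geq2,
\]
where the $n$ arguments are distributed in order. By Proposition \ref{multi}, the norm of $M_n$ as a map into $F(I)$ is at most the $n$th Taylor coefficient of the solution $y(\tau)$ of $y=\tau+C(y^3+y^5)$, $y(0)=0$. This coefficient is at most $C_1^{n-1}$ for some $C_1$. Decrease $\varepsilon_0$ so that $C_1\varepsilon_0\leq1/2$. Then the series $\sum_nM_n(u_0,\dots,u_0)$ converges, has norm at most $2\varepsilon_0$, and solves \eqref{eq:int}. Hence
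\begin{equation}\label{eq:series}
u=\sum_{n\geq1}M_n(u_0,\dots,u_0),
\end{equation}
which completes the proof of (c).

We turn to (d), where we may assume $s>0$. For dyadic $\lambda\geq1$ let $P_{\leq\lambda}$ be the sharp Fourier projection to $|\xi|\leq\lambda$. Put $P_{\leq1/2}=0$ and $P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/2}$. Telescoping gives $M_n(\phi_1,\dots,\phi_n)=\sum_{j=1}^n\sum_\lambda f_{j,\lambda}$, with
\[
f_{j,\lambda}=M_n(P_{\leq\lambda/2}\phi_1,\dots,P_{\leq\lambda/2}\phi_{j-1},P_\lambda\phi_j,P_{\leq\lambda}\phi_{j+1},\dots,P_{\leq\lambda}\phi_n).
\]
On $H^\infty$ the map $M_n$ is built from products, conjugations and Fourier multipliers. So $f_{j,\lambda}(t)$ has Fourier support in $|\xi|\leq n\lambda$. Since $s>0$, Schur's test shows that
\[
\Big\|\sum_\lambda f_{j,\lambda}(t)\Big\|_{H^s}\les_sn^s\Big(\sum_\lambda\lambda^{2s}\norm{f_{j,\lambda}(t)}_2^2\Big)^{1/2}.
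\]
Thus the sum over $\lambda$ converges in $C(I;H^s)$, and
\[
\norm{M_n(\phi_1,\dots,\phi_n)}_{C(I;H^s)}\les_sn^sC_1^{n-1}\sum_{j=1}^n\norm{\phi_j}_{H^s}\prod_{l\neq j}\norm{\phi_l}_2.
\]
Consequently \eqref{eq:series} converges in $C(I;H^s)$, uniformly in $I$. Replacing $u_0$ by $v_0$ one argument at a time and summing over $n$ gives \eqref{eq:Hs}.

If $u_0\in H^\infty$, the partial sums of \eqref{eq:series} lie in $C^1(I;H^\infty)$ and converge both in $F(I)$ and in $C(I;H^\infty)$. Hence $\D_\delta(u)=-i\I_0\mathcal N_\delta(u)$, and $u$ is a classical solution. It satisfies
\[
\partial_t|u|^2=-2\operatorname{div}\mathbf j,\qquad\mathbf j=\im(\bar u\nabla u)+A|u|^2.
\]
So mass is conserved, and by \eqref{eq:lip} this extends to $L^2$ data. When $\delta=0$, the same identity and \eqref{eq:A} show that the vector field
\[
(\partial_tA_1-\partial_1A_0+\mathbf j_2,\ \partial_tA_2-\partial_2A_0-\mathbf j_1)
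\]
has zero divergence and zero curl. It belongs to $L^4(\R^2)$, so it vanishes. The other equations of \eqref{eq:CSS} follow directly from \eqref{eq:main} and \eqref{eq:A}. This proves (a) and (d).

For (b), let $v\in F(I)$ be another solution with the same datum. The set $\{t:u(t)=v(t)\}$ is closed and contains $0$. Let $t_*$ belong to it, and let $J$ be a small neighborhood of $t_*$ in $I$. We have $\omega_v(J)\to0$ as $|J|\to0$. For smooth functions this follows from \eqref{eq:dual} with $(q,r)=(\infty,2)$, and it extends to $F(I)$ by density. Since $\norm{v(t_*)}_2\leq\varepsilon_0$, we get $\norm{v}_{F(J)}\leq2\varepsilon_0$ for small $J$. Then \eqref{eq:contr}, with initial time $t_*$, forces $u=v$ on $J$. So the set is also open, and it equals $I$.

It remains to prove (e). By \eqref{eq:V2} and (a), $U(-t)u(t)$ has finite quadratic variation on $\R$. It therefore converges in $L^2$ as $t\to\pm\infty$. If $u_0\in H^{s+1}$, it is bounded in $H^{s+1}$ by \eqref{eq:Hs}, so it converges in $H^s$ by interpolation. For $u_0\in H^s$ we approximate by $P_{\leq\lambda}u_0$ and use \eqref{eq:Hs} again.

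By \eqref{eq:lip}, the map $u_0\mapsto u_\pm-u_0$ has Lipschitz constant at most $1/3$ in $L^2$, and it vanishes at $0$. Hence $u_0\mapsto u_\pm$ is bi-Lipschitz. By the contraction principle, every $u_\pm$ of norm at most $\varepsilon_0/2$ has a preimage of norm at most $\varepsilon_0$. Conservation of mass gives $\norm{u_0}_2=\norm{u_\pm}_2$, which completes the proof. \qed

\section{Ill-posedness Result}

We prove Theorem \ref{illposed}. Write $M_3(\phi)=M_3(\phi,\phi,\phi)$. Suppose that a $C^3$ extension exists. Differentiating \eqref{eq:series} three times at the origin, we would have
\begin{equation}\label{eq:C3}
\sup_{|t|\leq T}\norm{M_3(\phi)(t)}_{H^s}\leq C\norm{\phi}_{H^s}^3\qquad\text{for all Schwartz }\phi.
\end{equation}

We first find $\phi$ with $M_3(\phi)\neq0$. Let $\phi_0\neq0$ be real, radial, smooth and supported in $|x|<1$. Let $e=(3,0)$ and $\phi=\phi_0+\phi_0(\cdot-e)$. Since $\phi$ is real,
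\[
\im\big[\Cu_0(\phi,\phi,\phi)-g\phi^3\big]=(k_0*\phi^2)\cdot\nabla\phi.
\]
On $|x|<1$ the field $k_0*\phi_0^2$ is orthogonal to $\nabla\phi_0$. By Newton's theorem, the right side there equals $\norm{\phi_0}_2^2\,k_0(x-e)\cdot\nabla\phi_0(x)$, which is not identically zero. Moreover
\[
M_3(\phi)(t)=-it\big[\Cu_0(\phi,\phi,\phi)-g\phi^3\big]+o(t)\quad\text{in }L^2\text{ as }t\to0.
\]
So we can fix $t\in(0,T]$ with $M_3(\phi)(t)\neq0$.

The operator $\nabla_x-\nabla_y$ commutes with multiplication by $e^{i\xi\cdot(x+y)}$. Hence $M_3$ commutes with the Galilean transformations in \eqref{eq:sym}:
\[
M_3(e^{i\xi\cdot x}\phi)(t,x)=e^{i(\xi\cdot x-t|\xi|^2)}M_3(\phi)(t,x-2t\xi).
\]
For large $|\xi|$ this function has $H^s$ norm at least $c|\xi|^s$, whereas $\norm{e^{i\xi\cdot x}\phi}_{H^s}\leq C|\xi|^s$. Then \eqref{eq:C3} would give $|\xi|^s\leq C|\xi|^{3s}$, which fails for large $|\xi|$ because $s<0$. \qed

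\section{Limit Behavior}

We prove Theorem \ref{limit}, starting with $s=0$. Let $u=S^0(u_0)$ and $u_\delta=S^\delta(u_0)$. Then
\[
u_\delta-u=\big[\D_\delta(u_\delta)-\D_\delta(u)\big]+\big[\D_\delta(u)-\D_0(u)\big].
\]
The first bracket is absorbed by \eqref{eq:contr}. For the second we repeat the proof of \eqref{eq:tri}, using the last assertion of Lemma \ref{null}, and apply \eqref{eq:dual} to the quintic terms. The resulting bound holds for smooth $u$ and extends to $F(I)$ by continuity. Thus, for every $I\ni0$,
\begin{align*}
\norm{u_\delta-u}_{F(I)}\les{}&\norm{(1-m_\delta)\Lambda(u\otimes u)}_{L^2(\R\times\R^4)}\\
&+\norm{(\Q_\delta^1-\Q_0^1)(u,\dots,u)}_{L^{4/3}(\R\times\R^2)}\\
&+\norm{(\Q_\delta^2-\Q_0^2)(u,\dots,u)}_{L^{8/7}(\R;L^{8/5})}.
\end{align*}
The right side does not depend on $I$.

By Theorem \ref{t11}(a) and Proposition \ref{bilinear}, we have $\Lambda(u\otimes u)\in L^2(\R\times\R^4)$. So the first term tends to zero by dominated convergence. The bounds \eqref{eq:quintic} were proved with $|k_0|$ and $|u|$ in place of $k_\delta$ and $u$, so they provide majorants for the other two terms. Since $k_\delta\to k_0$ pointwise away from the origin, these terms also tend to zero. This settles the case $s=0$.

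Let now $s>0$, and let $\phi_\lambda=P_{\leq\lambda}u_0$. By \eqref{eq:Hs},
\[
\sup_{\delta\geq0}\norm{S^\delta(u_0)-S^\delta(\phi_\lambda)}_{L^\infty(\R;H^s)}\to0\qquad\text{as }\lambda\to\infty.
\]
For fixed $\lambda$, the solutions $S^\delta(\phi_\lambda)$ are bounded in $L^\infty(\R;H^{s+1})$ uniformly in $\delta$, and they converge to $S^0(\phi_\lambda)$ in $L^\infty(\R;L^2)$. By interpolation they converge in $L^\infty(\R;H^s)$. The theorem follows on letting first $\delta\to0$ and then $\lambda\to\infty$. \qed

\begin{thebibliography}{99}

\bibitem{Bej} I. Bejenaru, A new resolution space for nonlinear Schr\"odinger equations and applications, arXiv:2606.13927.

\bibitem{BBS} L. Berg\'e, A. de Bouard and J.-C. Saut, Blowing up time-dependent solutions of the planar, Chern-Simons gauged nonlinear Schr\"odinger equation, Nonlinearity 8 (1995).

\bibitem{BPST} N. Burq, F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential, J. Funct. Anal. 203 (2003).

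\bibitem{Gub} M. Gubinelli, Controlling rough paths, J. Funct. Anal. 216 (2004).

\bibitem{Guo} Z. Guo, Local well-posedness and a priori bounds for the modified Benjamin-Ono equation, Adv. Differential Equations 16 (2011).

\bibitem{GW} Z. Guo and B. Wang, Global well-posedness and limit behavior for the modified finite-depth-fluid equation, arXiv preprint, September 2008.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{Had} S. Hadama, Small-data $L^2$ theory for the intermediate NLS and the Calogero-Moser derivative NLS, arXiv:2608.01138.

\bibitem{Huh} H. Huh, Energy solution to the Chern-Simons-Schr\"odinger equations, Abstr. Appl. Anal. (2013).

\bibitem{IK} A. D. Ionescu and C. E. Kenig, Global well-posedness of the Benjamin-Ono equation in low-regularity spaces, J. Amer. Math. Soc. 20 (2007).

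\bibitem{IO} R. J. Iorio and M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, Comm. Math. Phys. 27 (1972).

\bibitem{JP} R. Jackiw and S.-Y. Pi, Classical and quantal nonrelativistic Chern-Simons theory, Phys. Rev. D 42 (1990).

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).

\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005).

\bibitem{Lim} Z. M. Lim, Large data well-posedness in the energy space of the Chern-Simons-Schr\"odinger system, J. Differential Equations 264 (2018).

\bibitem{LS} B. Liu and P. Smith, Global wellposedness of the equivariant Chern-Simons-Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016).

\bibitem{LST} B. Liu, P. Smith and D. Tataru, Local wellposedness of Chern-Simons-Schr\"odinger, Int. Math. Res. Not. (2014); arXiv:1212.1476.

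\bibitem{LR} D. Lundholm and N. Rougerie, The average field approximation for almost bosonic extended anyons, J. Stat. Phys. 161 (2015).

\bibitem{OP} S.-J. Oh and F. Pusateri, Decay and scattering for the Chern-Simons-Schr\"odinger equations, Int. Math. Res. Not. (2015).

\bibitem{Simon} B. Simon, Best constants in some operator smoothness estimates, J. Funct. Anal. 107 (1992).

\bibitem{Tit} E. C. Titchmarsh, Eigenfunction Expansions Associated with Second-order Differential Equations, Part I, 2nd ed., Clarendon Press, 1962.

\bibitem{Wat} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.

\bibitem{Wei} J. Weidmann, Spectral Theory of Ordinary Differential Operators, Lecture Notes in Math. 1258, Springer, 1987.

\bibitem{Young} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, Acta Math. 67 (1936).

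\end{thebibliography}
\end{document}
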